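\documentclass[11pt]{article}
\usepackage[right=3cm,left=3cm,textheight=22cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\W{\mathcal{W}}
\def\D{\mathcal{D}}
\def\A{\mathcal{A}}
\def\Hex{\mathsf{H}}
\def\m{\mathsf{m}}
\def\one{\mathbf{1}}
\def\d{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

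\title{Wulff Shape of Global Minimisers\\ for the Discrete Interaction Energy in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Global minimisers of the energy of $N$ particles in the plane are shown to form a single crystal with a definite convex shape as $N\to\infty$. The pair potential is smooth, may have infinite range, and has a narrow well. No lattice is imposed, so elastic deformations, dislocations and grain boundaries all compete. We prove that minimisers have diameter of order $\sqrt N$, that their lattice orientation is asymptotically constant, and that after rescaling they converge in Hausdorff distance to a Wulff shape. We also obtain the term of order $\sqrt N$ in the minimal energy. The proof combines a compactness estimate for the orientation, a gluing construction and an isoperimetric inequality for polycrystals. It applies to all sufficiently steep power-law potentials and to Morse potentials with sufficiently strong repulsion.
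\end{abstract}

\tableofcontents

\section{Introduction and main results}

Particles which repel at short distances and attract at long ones gather into clusters. Determining the size and shape of a large optimal cluster is a basic question, both in models of collective behaviour and in the theory of solids. Given a potential $V\colon(0,\infty)\to\R$, the \emph{interaction energy} of a finite set $X\subset\R^2$ and the minimal energy of $N$ particles are
\[
E(X)=\sum_{\{x,y\}\subset X}V(|x-y|),\qquad E_N=\inf_{\#X=N}E(X).
\]
A set attaining $E_N$ is called a \emph{global minimiser}, or just a minimiser.

There are two regimes. For locally integrable potentials which are not H-stable, Ca\~nizo, Carrillo \& Patacchini \cite{CCP} proved under mild assumptions that the continuum energy has compactly supported minimisers, and these describe large clusters \cite{CP}. In the stable regime a cluster should instead occupy an area of order $N$. The expectation, which goes back to Wulff, is that it is one crystal whose shape minimises an anisotropic perimeter. The existence of a limiting shape is part of the crystallisation problem as formulated in \cite{BL} and \cite[Section 3]{CR}, where the available results are also reviewed. Here we prove the full statement in the plane for a class of potentials containing the two families of \cite{CCP} in a stable range of parameters.

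We identify $\R^2$ with $\C$, write $z\cdot z'$ for the real scalar product, and set
\[
\Lambda=\Z+e^{i\pi/3}\Z,\qquad \rho=\frac2{\sqrt3},\qquad e_*=\frac12\sum_{v\in\Lambda\setminus\{0\}}V(|v|).
\]
These are the triangular lattice, its density and its energy per particle. Our first assumption fixes the units and the sign of the tail.

\begin{hyp}\label{h1}
$V$ is of class $C^2$, $V(1)=-1$, $V\le0$ on $[1,\infty)$, and $\sum_{v\in\Lambda\setminus\{0\}}|v|V'(|v|)=0$.
\end{hyp}

The other three involve a small parameter $\delta>0$. They say that the well is narrow, that it is stiff, and that the tail is weak.

\begin{hyp}\label{h2}
$V\ge1/\delta$ on $(0,1-\delta]$ and $V\ge-\delta$ on $[1+\delta,\infty)$.
\end{hyp}

\begin{hyp}\label{h3}
$V(1+t)\ge-1+V'(1)t+t^2/\delta$ for $|t|\le\delta$.
\end{hyp}

\begin{hyp}\label{h4}
$|V(r)|+|V'(r)|+|V''(r)|\le\delta r^{-20}$ for $r\ge6/5$.
\end{hyp}

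We say that two sets are \emph{$\eta$-close in $B$} if each point of either set which lies in $B$ is within distance $\eta$ of the other set.

\begin{thm}\label{thm:main}
There are universal constants $\delta_0,K>0$ with the following property. Let $V$ satisfy Hypotheses \ref{h1}--\ref{h4} with $\delta\le\delta_0$. Then minimisers exist for every $N$ and have diameter at most $K\sqrt N$. There is a convex body $\W$, depending only on $V$ and invariant under rotation by $\pi/3$, such that
\begin{equation}\label{eq:expansion}
E_N=e_*N+2\sqrt{|\W|/\rho}\,\sqrt N+o(\sqrt N).
\end{equation}
Let $\W_*=\W/\sqrt{\rho|\W|}$. Every sequence $(X_N)$ of minimisers can be moved by rigid motions so that, as $N\to\infty$:
\begin{enumerate}
\item[(i)] $X_N/\sqrt N\to\W_*$ in Hausdorff distance, and $\frac1N\sum_{x\in X_N}\delta_{x/\sqrt N}$ converges weakly to the uniform probability measure on $\W_*$;
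\item[(ii)] for all $R,\eta>0$, the set $X_N$ is $\eta$-close to $x+\Lambda$ in $B(x,R)$ for all but $o(N)$ points $x\in X_N$;
\item[(iii)] for all $\eta>0$, only $o(\sqrt N)$ of the particles at distance at least $\eta\sqrt N$ from $\sqrt N\,\partial\W_*$ have fewer than six others within distance $1+\delta$.
\end{enumerate}
As $\delta\to0$, the body $\W$ tends to the regular hexagon of inradius $1$, uniformly in $V$.
\end{thm}

No rotation depending on $x$ is allowed in (ii): the whole cluster has the same orientation. The body $\W$ is the Wulff set of the surface tension in Definition \ref{def:phi}, which accounts for any relaxation or reconstruction of the surface.

\begin{cor}\label{cor:examples}
There is $p_0>0$ such that, in suitable units of length and energy, Theorem \ref{thm:main} applies to
\begin{enumerate}
\item[(i)] the power-law potential $\dfrac{r^a}a-\dfrac{r^b}b$, whenever $b<a\le-p_0$;
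\item[(ii)] the Morse potential $C_Re^{-r/\ell_R}-C_Ae^{-r/\ell_A}$ with positive parameters, whenever $\ell_R<\ell_A$ and $\dfrac{C_R}{C_A}\ge\dfrac{\ell_R}{\ell_A}\,e^{p_0(\ell_A/\ell_R-1)}$.
\end{enumerate}
\end{cor}

\begin{rem}
We do not compute $p_0$, and the Lennard-Jones exponents $(a,b)=(-6,-12)$ are not covered. The words ``single crystal'' are meant in the sense of (ii) and (iii): we do not exclude $o(\sqrt N)$ interior defects.
\end{rem}

The bound on the diameter follows the plan of \cite{CCP}: mass must concentrate, and gaps cannot be large. Three further steps identify the shape. First, if $z_1,z_2,z_3\in\C$ are the directed sides of an almost equilateral triangle, then $\sum_jz_j^{6k+1}$ is \emph{quadratic} in the strain for every integer $k$. A discrete Stokes formula then bounds the variation of the macroscopic orientation by the energy (Proposition \ref{prop:compact}). Second, an almost optimal piece of surface can be attached to a perfect crystal at negligible cost, even if it contains dislocations (Proposition \ref{prop:upper}). Third, a polycrystal might save energy by exposing its cheapest facets everywhere, and we show that its grain boundaries cost more than it saves (Proposition \ref{prop:single}).

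Let us compare this with earlier work. For sticky discs and for Radin's piecewise linear potential, minimisers are exact subsets of a triangular lattice \cite{Har,HR,Rad}. In that situation Au Yeung, Friesecke \& Schmidt \cite{AFS} proved convergence to a regular hexagon. For more general short-range potentials they obtained subsequential limits of constant density and finite perimeter, without identifying them. Polycrystalline limits were derived in \cite{DNP,FKS,KZ} for rigid interactions, which admit no elastic deformation.

For smooth potentials of infinite range, Theil \cite{Th06} proved that $E_N/N\to e_*$ under hypotheses similar to ours. A three-dimensional version with a three-body term is in \cite{FT}. Lemma \ref{lem:exist} uses Theil's argument for the minimal distance, and Proposition \ref{prop:density} is a pointwise form of his energy estimate; we prove both in full. Surface energies with elastic relaxation were studied in \cite{Th11} for a prescribed reference lattice, and orientation fields of bounded variation were obtained in \cite{LL} for a continuum model of dislocations. To our knowledge, neither the limiting shape, nor a common orientation, nor \eqref{eq:expansion} was known for a pair potential such as those of Corollary \ref{cor:examples}.

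Section \ref{sec:estimates} contains the estimates at the scale of the particles and the bound on the diameter. Section \ref{sec:macro} treats the macroscopic limit and completes the proof of Theorem \ref{thm:main}. Corollary \ref{cor:examples} is proved in Section \ref{sec:examples}.

\section{Estimates on minimisers}\label{sec:estimates}

In Sections \ref{sec:estimates} and \ref{sec:macro} we assume Hypotheses \ref{h1}--\ref{h4}, with $\delta$ below a universal threshold. The constants $C,c>0$ are universal, while $C_V$ may depend on $V$ and $\delta$. The hypotheses give $|V'(1)|\le C\delta$, and the negative part of $V$ satisfies $V_-(r)\le C(1+r)^{-20}$. We write
\[
F(X)=E(X)-e_*\#X,\qquad F_N=E_N-e_*N,\qquad F_0=0.
\]

\subsection{Existence and local structure}

A finite set is \emph{separated} if its points are at mutual distances greater than $1-\delta$.

\begin{lem}\label{lem:exist}
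We have $F_{M+N}\le F_M+F_N$. If $\#X=N$ and $E(X)<E_N+\frac12$, then $X$ is separated, and its orthogonal projection on any line has no gap longer than $2N^{1/10}$. In particular, minimisers exist.
\end{lem}

\begin{proof}
Given nonempty sets $Y$ and $Z$, let $y$ be a rightmost point of $Y$ and translate $Z$ so that $y+1$ is a leftmost point of $Z$. By Hypothesis \ref{h1} their mutual interaction is then at most $-1$. This proves subadditivity. If a gap longer than $2N^{1/10}$ splits $X$ in two, the interaction of the parts is at least $-\frac12$ by Hypothesis \ref{h4}. The same operation then lowers the energy by at least $\frac12$, which is impossible.

Let $n$ be the largest number of points of $X$ in a closed disc of diameter $1-\delta$. Covering the plane by such discs gives $\sum_yV_-(|x-y|)\le Cn$ for all $x\in X$. If $n\ge2$, the terms of $E(X)$ involving the points of a fullest disc add up to at least $n(n-1)/(2\delta)-Cn^2\ge1$. Moving these points far from each other and from the rest lowers the energy by at least $1$. Hence $n=1$. Existence now follows by compactness.
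\end{proof}

Let $X$ be separated; we call its points \emph{sites}. A \emph{bond} is a pair $\beta=\{x,y\}$ of sites with $|x-y|\le1+\delta$, and its \emph{strain} is $\epsilon_\beta=|x-y|-1$. A \emph{triangle} always means a triangle whose three sides are bonds. By separation, bonds do not cross, a triangle contains no further site, two bonds at a site make an angle of at least $\pi/3-C\delta$, and no site has seven others within distance $1.05$. Set
\[
d(x)=\tfrac12(6-\deg x),\qquad q(x)=\sum_{\beta\ni x}\epsilon_\beta^2,\qquad \D(X)=\sum_{x\in X}\big(d(x)+q(x)\big),
\]
where $\deg x$ is the number of bonds at $x$. A site with $d(x)>0$ is a \emph{defect}.

A site is \emph{interior} if neither it nor any of its neighbours is a defect. Consecutive neighbours of an interior site are at distance $1+O(\delta)$. Since they have six bonds each, they must be bonded to one another. Thus an interior site is surrounded by six triangles.

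Let $\Omega_X$ be the union of the triangles. A directed bond is \emph{free} if there is no triangle on its left. By the preceding observation,
\begin{equation}\label{eq:count}
\#\{\text{non-interior sites}\}+\#\{\text{free bonds}\}+\Per(\Omega_X)\le C\sum_xd(x).
\end{equation}
Finally, let $s_r(x)=1$ if $B(x,r)$ contains a defect. Otherwise let $s_r(x)$ be the largest $|\epsilon_\beta|$ among the bonds with an end in $B(x,r)$. Then
\begin{equation}\label{eq:s}
s_r(x)^2\le2\sum_{y\in X\cap B(x,r)}\big(d(y)+q(y)\big).
\end{equation}

\begin{lem}\label{lem:rigid}
There is $c_0>0$ with the following property. If $r\ge1$ and $s:=s_{r+10}(x)\le c_0r^{-2}$, then $X$ is $Cr^2s$-close in $B(x,r)$ to $x+a\Lambda$, for some $a\in\C$ with $|a|=1$. Two sites in $B(x,r)$ are bonded if and only if the corresponding lattice points are adjacent.
\end{lem}

\begin{proof}
Each site $y\in B(x,r+2)$ is interior, and its six triangles have sides $1+O(s)$. Its neighbours are therefore $y+a_y\zeta+O(s)$, where $|a_y|=1$ and $\zeta$ runs over the sixth roots of unity. If $y$ and $y'$ are bonded, their common bond shows that $a_{y'}=a_y+O(s)$ up to such a root. Put $a=a_x$. Along a path of bonds $x=y_0,\dots,y_n$ in $B(x,r+2)$ we get
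\[
y_{j+1}-y_j=a\zeta_j+O((j+1)s),\qquad y_n=x+a\sum_{j<n}\zeta_j+O(n^2s),\qquad \zeta_j^6=1.
\]
Moreover any choice of the $\zeta_j$ is realised, as long as the path stays in that disc.

Every site in $B(x,r)$ is joined to $x$ inside $B(x,r)$ by at most $Cr$ bonds: following the bond whose direction is nearest to that of $x$ reduces the distance to $x$ by at least $\frac14$. The same holds in the lattice. This proves the closeness. Choose $c_0$ so that $Cc_0\le1/100$. The last statement then follows because a site with six bonds has no other site within distance $1.05$.
\end{proof}

\subsection{A local energy density}

The energy of one site contains terms which are linear in the strain. We remove them by transferring energy between sites. Let
\[
G(t)=V(1+t)+1-V'(1)t,\qquad\text{so that}\quad t^2/\delta\le G(t)\le C_Vt^2\quad\text{for }|t|\le\delta.
\]

\begin{prop}\label{prop:density}
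For separated $X$ there are numbers $F_x=F_x(X)$, $x\in X$, invariant under rigid motions, such that $\sum_xF_x=F(X)$ and
\begin{equation}\label{eq:density}
\Big|F_x-d(x)-\frac12\sum_{\beta\ni x}G(\epsilon_\beta)\Big|\le C\delta\sum_{y\in X}\frac{d(y)+q(y)}{(1+|x-y|)^6}.
\end{equation}
If two separated sets $X,Y\ni x$ coincide in $B(x,r)$, then
\begin{equation}\label{eq:local}
|F_x(X)-F_x(Y)|\le C_V(1+r)^{-4}.
\end{equation}
\end{prop}

\begin{proof}
\underline{Step 1: a lattice identity.} Fix an integer $k\ge2$, put $r=\sqrt k$, and let $n_k\le Cr$ be the number of $v\in\Lambda$ with $|v|^2=k$. For $U\colon\Lambda\to\C$ write
\[
\mathcal L_{\{v,w\}}(U)=(U(v)-U(w))\cdot\frac{v-w}{|v-w|}.
\]
Extend $U$ affinely to each lattice triangle. Then $\mathcal L_{\{0,v\}}(U)$ is the integral of $|v|^{-2}\,v\cdot(\nabla U)v$ along $[0,v]$. On each triangle the symmetric part of $\nabla U$ is a linear function of the numbers $\mathcal L_b(U)$ of its three sides. Hence
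\begin{equation}\label{eq:lambda}
\sum_{|v|^2=k}\mathcal L_{\{0,v\}}(U)=\sum_b\lambda_k(b)\mathcal L_b(U),\qquad \sum_b|\lambda_k(b)|\le Cr^2,
\end{equation}
where $b$ runs over the lattice bonds in $\overline B(0,r+1)$. By averaging we make $\lambda_k$ invariant under the twelve orthogonal symmetries of $\Lambda$.

If two lattice bonds $\{v,w\}$ and $\{v',w'\}$ satisfy $|v|=|v'|$ and $|w|=|w'|$, an orthogonal map takes one to the other. It takes $v-w$ to $v'-w'$, so it is a symmetry of $\Lambda$. Thus $\lambda_k(\{v,w\})$ is a symmetric function $\lambda_k(|v|^2,|w|^2)$ of two integers, which we extend by zero. Taking $U(v)=v$ gives $\sum_b\lambda_k(b)=n_kr$. Since bonds have three directions,
\begin{equation}\label{eq:third}
\sum_{z\in\Lambda}\lambda_k(b-z)=n_kr/3\qquad\text{for every lattice bond }b.
\end{equation}

\underline{Step 2: transfer to $X$.} Let $\langle z\rangle=\lfloor|z|^2+\frac12\rfloor$. For a site $x$ and a bond $\beta=\{y,y'\}$ set $\lambda_k(x,\beta)=\lambda_k(\langle y-x\rangle,\langle y'-x\rangle)$. This is $O(r^2)$, and it vanishes unless $\beta\subset B(x,r+2)$. With $s=s_{20r}(x)$ we claim that
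\begin{gather}
\Big|\sum_{\langle y-x\rangle=k}V(|y-x|)-n_kV(r)-V'(r)\sum_\beta\lambda_k(x,\beta)\epsilon_\beta\Big|\le C\delta r^{-10}s^2,\label{eq:a}\\
\Big|\sum_{z\in X}\lambda_k(z,\beta)-n_kr/3\Big|\le Cr^{10}s^2\qquad\text{for every bond }\beta\ni x.\label{eq:b}
\end{gather}
The left-hand sides are always at most $C\delta r^{-16}$ and $Cr^4$ respectively. We may therefore assume $s\le c_1r^{-3}$, with $c_1$ small and universal. Lemma \ref{lem:rigid} on $B(x,5r)$ writes the sites there as $x+a(v+U(v))$, with $v\in\Lambda$ and $|U|\le t:=Cr^2s\le Cc_1/r$. Rounding the squared distance of two such sites gives exactly the squared lattice distance. So the left-hand side of \eqref{eq:b} vanishes by \eqref{eq:third}. The distance itself is $|v-w|+\mathcal L_{\{v,w\}}(U)+O(t^2)$. Taylor's formula and \eqref{eq:lambda} then bound the left-hand side of \eqref{eq:a} by $C\delta r^{-20}r^2t^2$, which proves the claim.

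\underline{Step 3: conclusion.} Put $J(x,\beta)=\frac12\sum_{k\ge2}V'(\sqrt k)\lambda_k(x,\beta)$ and
\[
F_x=\frac12\sum_{y\ne x}V(|x-y|)-e_*-\sum_\beta J(x,\beta)\epsilon_\beta+\frac12\sum_{\beta\ni x}\epsilon_\beta\sum_{z\in X}J(z,\beta).
\]
The last two terms cancel on summing over $x$. Since $|J(x,\beta)|\le C(1+\dist(x,\beta))^{-16}$, we have \eqref{eq:local}.

Hypothesis \ref{h1} gives $\frac16\sum_{k\ge2}n_k\sqrt k\,V'(\sqrt k)=-V'(1)$. Sites $y$ not bonded to $x$ with $0<|x-y|^2<\frac32$ contribute $O(\delta)$, and by Lemma \ref{lem:rigid} they exist only if $s_{20}(x)\ge c$. Summing \eqref{eq:a} and \eqref{eq:b} over $k$ we therefore get
\[
F_x=3+\frac12\sum_{\beta\ni x}\big(V(1+\epsilon_\beta)-V'(1)\epsilon_\beta\big)+O\Big(\delta\sum_{k\ge2}k^{-5}s_{20\sqrt k}(x)^2\Big).
\]
Together with \eqref{eq:s}, this is \eqref{eq:density}.
\end{proof}

We record three consequences of \eqref{eq:density}. The last is obtained from the $N$ points of $\Lambda$ nearest to the origin.
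\begin{gather}
F(X)\ge(1-C\delta)\sum_x\Big(d(x)+\frac{q(x)}{2\delta}\Big)\ge\frac12\D(X),\label{eq:coercive}\\
|F_x|\le C_V\big(s_r(x)^2+r^{-4}\big)\qquad(r\ge1),\label{eq:small}\\
F_N\le C\sqrt N.\label{eq:rough}
\end{gather}

\subsection{Uniform bound on the diameter of minimisers}

\begin{lem}\label{lem:diam}
Let $X$ be a minimiser with $N$ points, $\Pi$ an orthogonal projection on a line, and $S$ a compact interval of that line which meets $\Pi X$. Let $m$ be the number of sites with $\Pi x\notin S$. Then
\[
\dist(\Pi x,S)\le C\sqrt m+CN^{1/4}\qquad\text{for all }x\in X.
\]
In particular $\diam X\le C\sqrt N$.
\end{lem}

\begin{proof}
\underline{Step 1: concentration.} Let $Y$ be separated, with $n/2\le\#Y\le n$ and $\D(Y)\le C_1\sqrt n$. We claim that some disc of radius $C\sqrt n$ contains $\theta n$ of its points, where $\theta>0$ depends only on $C_1$. This is trivial for bounded $n$. For large $n$, \eqref{eq:count} gives $cn\le|\Omega_Y|\le Cn$ and $\Per(\Omega_Y)\le CC_1\sqrt n$. Tile the plane by squares $Q$ of area $2|\Omega_Y|$. The relative isoperimetric inequality gives $\sum_Q|\Omega_Y\cap Q|^{1/2}\le CC_1\sqrt n$. Hence $\max_Q|\Omega_Y\cap Q|\ge cn/C_1^2$, and the claim follows.

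\underline{Step 2: exhaustion.} For $Y\subset X$ let $I(Y)=\sum_{y\in Y,\,z\in X\setminus Y}V_-(|y-z|)$. Minimality and subadditivity give $F(X)\le F(X\setminus Y)+F_{\#Y}$. By \eqref{eq:coercive} and \eqref{eq:rough},
\begin{equation}\label{eq:subset}
\tfrac12\D(Y)\le F(Y)\le C\sqrt{\#Y}+I(Y).
\end{equation}
Starting from $S_0=S$, we construct increasing sets $S_j$, each a union of at most $j+1$ compact intervals. Suppose that $m_j\ge1$ sites project outside $S_j$, and let $Y_t=\{x\in X:\dist(\Pi x,S_j)>t\}$. Then
\[
\int_0^\infty I(Y_t)\d t\le\sum_{y\in Y_0}\sum_{z\ne y}|y-z|\,V_-(|y-z|)\le Cm_j,
\]
so $I(Y_t)\le C\sqrt{m_j}$ for some $t\le\sqrt{m_j}$. Let $S_{j+1}$ be the closed $t$-neighbourhood of $S_j$. If $\#Y_t\ge m_j/2$, add to it the projection of the disc provided by \eqref{eq:subset} and Step 1. In both cases
\[
m_{j+1}\le(1-c)m_j,\qquad |S_{j+1}|\le|S_j|+C(j+1)\sqrt{m_j}.
\]
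After at most $C\log(2N)$ steps we have $\Pi X\subset S_j$ and $|S_j\setminus S|\le C\sqrt m$. By Lemma \ref{lem:exist}, each gap of $S_j$ between two points of $\Pi X$ has length at most $2N^{1/10}$. This proves the estimate. For the diameter, take $S$ to be a point.
\end{proof}

\section{The macroscopic limit}\label{sec:macro}

\subsection{Compactness of the orientation}

Let $X$ be separated. For a directed bond $e=(x,y)$ put $z_e=y-x$ and $u_e=(z_e/|z_e|)^6$, and let $n_e=iz_e/|z_e|$ be its left normal. For a triangle $T$, let $s_T$ be the largest absolute strain of its sides, and let $u_T$ be the sum of their three values $u_e$, normalised to modulus one. The \emph{orientation} $u_X$ equals $u_T$ on each $T$ and vanishes outside $\Omega_X$.

We regard a real trigonometric polynomial $f$ as a Laurent polynomial which is real on the unit circle. We write $\|f\|_\infty$ for its maximum modulus there, and $C_f$ for constants depending only on $f$.

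\begin{lem}\label{lem:stokes}
For every such $f$ and every $\xi\in C^1(\R^2;\R^2)$,
\begin{multline*}
\Big|\int_{\Omega_X}f(u_X)\dv\xi-\sum_{e\text{ free}}f(u_e)\int_e\xi\cdot n_e\Big|\\
\le C_f\delta\sum_{e\text{ free}}\sup_e|\xi|+C_f\sum_T\Big(s_T^2\sup_T|\xi|+s_T\int_T|\nabla\xi|\Big).
\end{multline*}
\end{lem}

\begin{proof}
Let $\omega=e^{2\pi i/3}$ and $g(z)=zf(z^6)$. This function is holomorphic away from $0$, with $g(\omega z)=\omega g(z)$ and $g'(\omega z)=g'(z)$. The anticlockwise sides of $T$ are $z_j=a\omega^j+h_j$ for $j=0,1,2$, where $|a|=1$, $|h_j|\le Cs_T$ and $\sum h_j=0$. Therefore
\begin{equation}\label{eq:closed}
\Big|\sum_jg(z_j)\Big|\le\Big|g(a)\sum_j\omega^j+g'(a)\sum_jh_j\Big|+C_fs_T^2=C_fs_T^2.
\end{equation}
View $\xi$ as complex-valued, let $\xi_T$ be its mean on $T$, and put $I_e=f(z_e^6)\int_e\bar\xi\d z$. Summing over the anticlockwise sides of $T$,
\[
\sum_eI_e=f(u_T)\oint_{\partial T}\bar\xi\d z+\sum_e\big(f(z_e^6)-f(u_T)\big)\int_e(\bar\xi-\bar\xi_T)\d z+\bar\xi_T\sum_eg(z_e).
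\]
The first term has imaginary part $\int_Tf(u_T)\dv\xi$. The second is at most $C_fs_T\int_T|\nabla\xi|$ in modulus, by the trace and Poincar\'e inequalities. The third is bounded by \eqref{eq:closed}. Since $I_e$ changes sign when $e$ is reversed, the sum over all $T$ equals $-\sum_{e\text{ free}}I_e$. Take imaginary parts and use $|f(z_e^6)-f(u_e)|\le C_f\delta$.
\end{proof}

\begin{defn}
A sequence $(X_n,L_n)$, with $X_n$ separated and $L_n\to\infty$, is \emph{admissible} if the sets $X_n/L_n$ are uniformly bounded and $\D(X_n)=O(L_n)$. We associate with it
\[
u_n=u_{X_n}(L_n\,\cdot),\qquad \mu_n=\frac1{L_n}\sum_{x\in X_n}F_x\,\delta_{x/L_n},\qquad \sigma_n=\frac1{L_n}\sum_{x\in X_n}\Big(d(x)+\frac{q(x)}{2\delta}\Big)\delta_{x/L_n}.
\]
If $u_n\to u$ in $L^1$ and $\mu_n\rightharpoonup\mu$, we call $(u,\mu)$ a \emph{macroscopic limit}.
\end{defn}

\begin{prop}\label{prop:compact}
Every admissible sequence has a subsequence with a macroscopic limit $(u,\mu)$. Whenever this limit exists:
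\begin{enumerate}
\item[(i)] $\mu\ge0$, every weak limit point of $\sigma_n$ is at most $(1+C\delta)\mu$, and every weak limit point of $|\mu_n|$ is at most $C_V\mu$;
\item[(ii)] $u\in BV$ and $|u|=\one_\Omega$, where $\Omega$ is bounded and has finite perimeter, and $L_n^{-2}\sum_x\delta_{x/L_n}\rightharpoonup\rho\one_\Omega$;
\item[(iii)] for every real trigonometric polynomial $f$,
\begin{equation}\label{eq:BV}
|D(f(u)\one_\Omega)|\le(4\|f\|_\infty+C_f\delta)\,\mu.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We write $L=L_n$. By \eqref{eq:density}, the measures $\sigma_n$ and $|\mu_n|$ are bounded. Pass to a subsequence with $\sigma_n\rightharpoonup\sigma$ and $\mu_n\rightharpoonup\mu$. The kernel in \eqref{eq:density} is summable and concentrates at a point after rescaling. Hence $\mu\ge(1-C\delta)\sigma$, and limit points of $|\mu_n|$ are at most $C_V\sigma$. This is (i). There are $O(L^2)$ triangles, so
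\begin{equation}\label{eq:sumT}
\sum_Ts_T^2=O(L),\qquad\sum_Ts_T=O(L^{3/2}).
\end{equation}

\underline{Step 1: strong convergence.} Let $v_n$ equal $f(u_n)$ where $u_n\ne0$, and $0$ elsewhere. These functions are bounded and supported in a fixed disc $B$, and we may assume $v_n\rightharpoonup v$. Lemma \ref{lem:stokes} applied to $\xi(\cdot/L)$, with \eqref{eq:count} and \eqref{eq:sumT}, gives
\[
\Big|\int v_n\dv\xi\Big|\le O(1)\|\xi\|_{L^\infty}+O(L^{-1/2})\|\nabla\xi\|_{L^2}.
\]
The unit ball of $W_0^{1,4}(B)$ is totally bounded in the uniform norm, so $\int(v_n-v)\dv\xi\to0$ uniformly on it. Every function in $L^4(B)$ with mean zero is the divergence of a field in $W^{1,4}_0(B)$ of comparable norm \cite[Section III.3]{Gal}. Thus $v_n\to v$ in $L^{4/3}$. Taking for $f$ the real and imaginary parts, we obtain $u_n\to u$ in $L^1$, and $|u|$ is an indicator function $\one_\Omega$. All but $O(L)$ sites belong to six triangles, and $|T|=\sqrt3/4+O(s_T)$. With \eqref{eq:sumT} this gives the convergence of the densities.

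\underline{Step 2: the cost of a free bond.} We use the angle count behind the Gauss--Bonnet formula of \cite{DF}. For $e=(x,y)$, let $\alpha_e$ and $\alpha_e'$ be the angles at $x$ and $y$ between $e$ and the next bond on its left, taken to be $2\pi$ at a site of degree one. At each non-isolated site,
\begin{equation}\label{eq:angles}
d(x)=\sum_{e\text{ from }x}\Big(\frac{3\alpha_e}{4\pi}-\frac14\Big)+\sum_{e\text{ to }x}\Big(\frac{3\alpha'_e}{4\pi}-\frac14\Big).
\end{equation}
If $e$ is free, then $\alpha_e+\alpha_e'\ge\pi-C\delta$. Indeed, suppose $\alpha_e+\alpha_e'<\pi$. The far ends of the two next bonds are distinct, since $e$ is free, and their squared distance is
\[
|1-e^{i\alpha_e}-e^{-i\alpha_e'}|^2+O(\delta)=1-8\sin\frac{\alpha_e}2\sin\frac{\alpha_e'}2\cos\frac{\alpha_e+\alpha_e'}2+O(\delta).
\]
Separation gives the assertion, because both angles are at least $\pi/3-C\delta$.

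Multiply \eqref{eq:angles} by $\chi(x/L)$, with $\chi\ge0$ Lipschitz, and sum over $x$. A free bond starting at $x$ contributes at least $(\frac14-C\delta)\chi(x/L)-O(1/L)$. The six terms belonging to a triangle $T$ are $O(s_T)$ and add up to zero, so they contribute $O(s_T/L)$. Hence
\[
\limsup_n\frac1L\sum_{e\text{ free}}\sup_e\chi(\cdot/L)\le(4+C\delta)\int\chi\d\sigma.
\]
By the definition of $\sigma_n$ we also have $\limsup L^{-1}\sum_Ts_T^2\sup_T\chi(\cdot/L)\le C\delta\int\chi\d\sigma$. Taking $\chi=|\xi|$ and passing to the limit in Lemma \ref{lem:stokes} proves \eqref{eq:BV}. In particular $u$ and $|u|$ belong to $BV$.
\end{proof}

\begin{lem}\label{lem:typical}
Let an admissible sequence have the limit $(u,\mu)$, and let $R\ge2$ and $\eta>0$. The following holds for all $z$ outside a set of area $o(L_n^2)$. If $u(z/L_n)=0$, then $B(z,R)$ contains no site. If $u(z/L_n)=1$, then $X_n$ is $\eta$-close in $B(z,R)$ to a translate of $\Lambda$.
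\end{lem}

\begin{proof}
Fix $\eta'>0$, small in terms of $R$ and $\eta$. By \eqref{eq:s}, only $O(L_n)$ sites have $s_{2R+13}(x)>\eta'$. Discard the points within distance $R$ of them, and those where $|u_{X_n}(z)-u(z/L_n)|>\eta'$. Suppose that $z$ remains and that $B(z,R)$ contains a site $x$. Lemma \ref{lem:rigid} on $B(x,2R+3)$ shows that $z\in\Omega_{X_n}$ and $u_{X_n}(z)=a^6+O(R^2\eta')$. This is impossible if $u(z/L_n)=0$. If $u(z/L_n)=1$, then $z$ lies in a triangle, so such a site exists, and $a$ is within $O(R^2\eta')$ of a sixth root of unity.
\end{proof}

\subsection{The surface tension}

\begin{defn}\label{def:phi}
For a unit vector $\nu$, let $Q_\nu$ be the closed unit square centred at $0$ with two sides orthogonal to $\nu$. The \emph{surface tension} $\varphi(\nu)$ is the infimum of $\mu(Q_\nu)$ over all macroscopic limits $(u,\mu)$ such that $u=\one_{\{z\cdot\nu<0\}}$ almost everywhere in $Q_\nu$. Its \emph{Wulff set} is
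\[
\W=\{z\in\R^2: z\cdot\nu\le\varphi(\nu)\text{ for all unit vectors }\nu\}.
\]
\end{defn}

Multiplying a configuration by a unit complex number $a$ multiplies its orientation by $a^6$. So $\varphi$ and $\W$ are invariant under rotation by $\pi/3$. Testing with the points of $\Lambda$ in a large half-disc and using \eqref{eq:density}, we find $0\le\varphi\le C$. For $\nu=i$ the flat side carries one site with $d=1$ per unit length, so $\varphi(i)\le1+C\delta$. Thus
\begin{equation}\label{eq:inhex}
\W\subset(1+C\delta)\Hex,\qquad \Hex:=\{z: z\cdot ie^{ik\pi/3}\le1,\ k=0,\dots,5\}.
\end{equation}
We write $\gamma_{\mathcal K}$ for the support function of a compact convex set $\mathcal K$, and $\gamma=\gamma_\W$. Note that $\gamma\le\varphi$ on unit vectors.

The lower bound is a standard blow-up argument. We refer to \cite[Chapters 2 and 3]{AFP} for the facts on $BV$ functions used from now on.

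\begin{lem}\label{lem:lower}
Let $(u,\mu)$ be a macroscopic limit. On the reduced boundary $\partial^*\Omega$, let $\nu$ be the outer normal and write the inner trace of $u$ as $a^6$ with $|a|=1$. Then
\[
\mu(\partial^*\Omega)\ge\int_{\partial^*\Omega}\gamma(\bar a\nu)\d\mathcal H^1.
\]
\end{lem}

\begin{proof}
Let $g$ be the Radon--Nikodym derivative of $\mu$ with respect to $\mathcal H^1|_{\partial^*\Omega}$. At $\mathcal H^1$-almost every $z_0\in\partial^*\Omega$ we have, locally as $r\to0$,
\[
u(z_0+r\,\cdot)\to a^6\one_{\{z\cdot\nu<0\}},\qquad r^{-1}\mu(z_0+r\,\cdot)\rightharpoonup g(z_0)\mathcal H^1|_{\nu^\perp}.
\]
By a diagonal argument and Proposition \ref{prop:compact}(i), we can choose $r_j\to0$ and $n_j\to\infty$ with the following properties. The scales $L_j'=r_jL_{n_j}$ tend to infinity. At these scales, the orientations and energy measures of $X_j'=X_{n_j}-L_{n_j}z_0$ converge in $B(0,3)$ to the two limits above. The sum of $d+q$ over $B(0,3L_j')$ is $O(L_j')$.

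The sets $\bar aX_j'\cap B(0,2L_j')$ then form an admissible sequence. By \eqref{eq:local}, the truncation does not affect the limit in $B(0,1)$. The definition of $\varphi$ gives $g(z_0)\ge\varphi(\bar a\nu)\ge\gamma(\bar a\nu)$.
\end{proof}

Definition \ref{def:phi} imposes no boundary condition on the positions of the particles, so the matching upper bound needs a construction. For a convex polygon $P$ with sides $S_j$ and outer normals $\nu_j$, put $\Per_\varphi(P)=\sum_j\varphi(\nu_j)|S_j|$.

\begin{prop}\label{prop:upper}
Let $P$ be a convex polygon and $0<\eta<1/10$. For all large $L$ there is a separated set $Y_L$, equal to $\Lambda\cap LP$ outside a neighbourhood of $\partial(LP)$ whose width does not depend on $L$, such that
\[
\limsup_{L\to\infty}F(Y_L)/L\le\Per_\varphi(P)+C_V\eta\Per(P).
\]
\end{prop}

\begin{proof}
Fix $w\ge\max\{1/\eta,10/\delta\}$. We first build a tile for a side with normal $\nu$. We call the direction $\nu$ vertical.

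\underline{Step 1: a piece of surface.} Take a sequence $(X_n,L_n)$ whose limit is as in Definition \ref{def:phi}, with $\mu(Q_\nu)\le\varphi(\nu)+\eta$. Apply Lemma \ref{lem:typical} with radius $10w^2$ and accuracy $1/w$, and call the excluded points exceptional.

By Fubini's theorem, after passing to a subsequence, there is an open rectangle $A\subset Q_\nu$ centred at $0$ with the following properties. Its width lies in $(1-\eta,1)$, its height lies in $(\eta,2\eta)$, and $\mu(\partial A)=0$. The exceptional points on the two horizontal sides of $L_nA$ have length $o(L_n)$, and $u(\cdot/L_n)$ equals $1$ almost everywhere on the bottom side and $0$ almost everywhere on the top side. By Proposition \ref{prop:compact}(i), $\mu_n(A)\to\mu(A)\le\varphi(\nu)+\eta$.

Divide each horizontal side of $L_nA$ into segments of length $w^2$ and one shorter remainder. A full segment is \emph{good} if it is not almost entirely exceptional. All other segments are \emph{bad}. Now fix $n$ large, and write $X=X_n$, $\ell=L_n$ and $\A=\ell A$. We may assume that $\eta\ell\ge100w^2$, that the width of $\A$ is less than $\ell-10$, that the $10w$-neighbourhood of the bad segments can be covered by $\eta\ell$ unit discs, and that
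\begin{equation}\label{eq:tile}
\sum_{x\in X\cap\A}F_x(X)\le(\varphi(\nu)+2\eta)\ell.
\end{equation}
Within distance $5w^2$ of a good top segment, $X$ has no sites. Within distance $5w^2$ of a good bottom segment $I$, it is $1/w$-close to $\Lambda+\tau_I$ for some $|\tau_I|\le1$. There we write $x_I(v)$ for the site near $v+\tau_I$.

\underline{Step 2: the tile.} Let $z_1$ be the horizontal coordinate and $z_2$ the height above the bottom side of $\A$. Let $\chi$ equal $0$ on $(-\infty,-2w]$, equal $1$ on $[-w,\infty)$, and be affine in between. The tile $Z$ consists of $X\cap\A$ and, for each good bottom segment $I$, of the points
\[
v+\chi(v_2)\tau_I,\qquad v\in\Lambda,\quad v_1\in I^-,\quad -2w<v_2<2,\quad x_I(v)\notin\A,
\]
where $I^-$ is $I$ shortened by $2$ at each end. Let $\mathcal R$ be the open rectangle obtained by extending $\A$ by $2w$ downwards and by $1$ in the other three directions.

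Points added under different segments are at distance at least $2$. Near a good bottom segment $I$, consider the points added under $I$, the points of $X\cap\A$, and the points of $\Lambda$ with $z_2\le-2w$. They are the images of distinct lattice points under a map
\begin{equation}\label{eq:map}
v\mapsto v+\chi(v_2)\tau_I+\vartheta(v),\qquad|\vartheta|\le1/w.
\end{equation}
Such a map changes distances by a relative amount of at most $3/w<\delta$. Hence $Z\cup(\Lambda\setminus\mathcal R)$ is separated.

On the side of $LP$ with normal $\nu$, mark points at spacing $\ell$ and move each one to a nearest point of $\Lambda$. Translate $\A$, $\mathcal R$, $X$ and $Z$ by these lattice vectors. Do this for every side of $LP$, with its own tile, leaving out a bounded stretch near each corner so that tiles of different sides are far apart. Define $Y_L$ by deleting from $\Lambda\cap LP$ the points in the copies of $\mathcal R$ and inserting the copies of $Z$. This set is separated.

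\underline{Step 3: the energy.} Let $\Sigma$ consist of the vertical sides of the copies of $\A$, the vertical segments of length $2w$ below the endpoints of their bottom segments, and the part of $\partial(LP)$ outside the copies of $\A$. Since $w/w^2\le\eta$, it can be covered by $C\eta L\Per(P)+O(1)$ unit discs.

For $x\in Y_L$, let $r(x)=\dist(x,\Sigma)$, and let $h(x)$ be its distance to the horizontal sides of the copies of $\A$. If $x$ lies in a copy of $X\cap\A$, let $\tilde F_x$ be its energy in that copy of $X$. Otherwise let $\tilde F_x=0$. We claim that, unless $x$ is within distance $10w$ of a bad segment,
\begin{equation}\label{eq:error}
|F_x(Y_L)-\tilde F_x|\le C_V\Big(\frac1{(1+r(x))^4}+\frac{w^2}{(w+h(x))^4}\Big).
\end{equation}
The left-hand side is always at most $C_V$, so we may assume that $r(x)$ exceeds a large universal constant.

If $h(x)>4w$, consider the disc about $x$ of radius $\min\{r(x),h(x)/2\}-C$. There $Y_L$ coincides with the copy of $X$ if $x$ is in a copy of $\A$, and with $\Lambda$ otherwise. So \eqref{eq:error} follows from \eqref{eq:local} or from \eqref{eq:small}.

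If $h(x)\le4w$, then $x$ is near a bottom side, because there are no sites near good top segments. The disc about $x$ of radius $\min\{r(x),w\}-C$ stays away from $\Sigma$. Being convex, it meets the layer $-2w\le z_2\le0$ below at most one segment $I$. In this disc $Y_L$ is therefore either $\Lambda$ or the full image of $\Lambda$ under a map \eqref{eq:map}. It has no defects there, and its strains are at most $3/w$. The same holds for the copy of $X$, if $x$ belongs to one. Now \eqref{eq:small} gives \eqref{eq:error}.

On summing \eqref{eq:error}, the first term gives $C_V\eta L\Per(P)+O(1)$. The second gives $C_V\ell/w\le C_V\eta\ell$ per tile. The sites near bad segments also give $C_V\eta\ell$ per tile. Adding \eqref{eq:tile} over the tiles completes the proof.
\end{proof}

\subsection{Comparison with the hexagon}

\begin{lem}\label{lem:hexagon}
For every $\eta\in(0,1)$ we have $\Hex\subset(1+4\eta)\W$, provided $\delta$ is small in terms of $\eta$ alone.
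\end{lem}

\begin{proof}
On the unit circle let $f(u)=\frac56+\frac16\big(\frac{1+\operatorname{Re}u}2\big)^m$. For $|z|=1$ we have $\gamma_\Hex(iz)\le2/\sqrt3<6/5$, and $\gamma_\Hex(iz)=1$ when $z^6=1$. We can therefore fix $m=m(\eta)$ so that $f(z^6)\gamma_\Hex(iz)\le1+\eta$ for all such $z$.

Let $Y_L$ be given by Proposition \ref{prop:upper}, with arbitrary accuracy, and let $\xi\in C_c^1(\R^2;\R^2)$ take values in $\Hex$. The rescaled orientations of $Y_L$ tend to $\one_P$, and $f(1)=1$. So Lemma \ref{lem:stokes}, \eqref{eq:count} and \eqref{eq:coercive} give
\begin{equation}\label{eq:calib}
L\int_P\dv\xi\le\sum_{e\text{ free}}f(u_e)\int_e\xi(\cdot/L)\cdot n_e+C_f\delta F(Y_L)+o(L).
\end{equation}
Consider one connected component of the graph of bonds. Its free bonds form the boundary walks of its outer face and of its bounded faces with $k\ge4$ sides. If the outer walk has $k_\infty$ sides, Euler's formula gives
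\[
\sum_xd(x)=(k_\infty+3)+\sum_{\text{bounded faces}}(k-3)\ge\sum_{\text{free walks}}\max\{k/4,\,k-3\}.
\]
A walk with $k$ sides contributes at most $(1+\eta)(1+\delta)k$ to \eqref{eq:calib}. This is at most $(1+3\eta)(k-3)$ when $\delta\le\eta$ and $k\ge k_0(\eta)$. On a shorter walk $\sum_e\int_e\xi(\cdot/L)\cdot n_e=O(1/L)$, so we may replace $f$ by $f-\frac56$. The contribution is then at most $\frac16\cdot\frac2{\sqrt3}(1+\delta)k+O(1/L)\le k/4$.

By \eqref{eq:coercive}, the right-hand side of \eqref{eq:calib} is thus at most $(1+4\eta)F(Y_L)+o(L)$ for small $\delta$. It follows that $\int_P\dv\xi\le(1+4\eta)\Per_\varphi(P)$. The supremum of the left-hand side over $\xi$ is $\sum_j\gamma_\Hex(\nu_j)|S_j|$. Taking thin rectangles for $P$, and using that $\varphi$ is even and bounded, we get $\gamma_\Hex\le(1+4\eta)\varphi$.
\end{proof}

With \eqref{eq:inhex}, this shows that $\W$ is a convex body which tends to $\Hex$ as $\delta\to0$.

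\begin{cor}\label{cor:upper}
$\limsup_{N\to\infty}F_N/\sqrt N\le2\sqrt{|\W|/\rho}$.
\end{cor}

\begin{proof}
In Proposition \ref{prop:upper} we have $\#Y_L=\rho|P|L^2+O(L)$. For $L=\sqrt{N/(\rho|P|)}-N^{1/4}$ and large $N$, this gives $0\le N-\#Y_L=o(N)$. By subadditivity and \eqref{eq:rough},
\[
\limsup_{N\to\infty}F_N/\sqrt N\le\Per_\varphi(P)/\sqrt{\rho|P|}.
\]
Countably many of the half-planes $\{z\cdot\nu\le\varphi(\nu)\}$ already intersect in $\W$. Their finite intersections give polygons $P_j$ decreasing to $\W$, and $\Per_\varphi(P_j)=\int_{\partial P_j}z\cdot\nu=2|P_j|$. Take $P=P_j$ and let $j\to\infty$.
\end{proof}

\subsection{Minimisers are single crystals}

We use Wulff's theorem in the following form \cite{FM}. If $\mathcal K$ is a centrally symmetric convex body and $A$ has finite perimeter and finite positive area, then $\int_{\partial^*A}\gamma_{\mathcal K}(\nu)\ge2\sqrt{|\mathcal K||A|}$. Equality holds only if $A$ is homothetic to $\mathcal K$ up to a null set. We exploit it through the strict concavity of the square root, in the spirit of the trace inequalities of \cite{FMP}.

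\begin{prop}\label{prop:single}
Let $(u,\mu)$ be a macroscopic limit with $|\Omega|>0$ and $\mu(\R^2)\le\mathcal E:=2\sqrt{|\W||\Omega|}$. Then $u=a^6\one_\Omega$ for a constant $a$ with $|a|=1$, and $\Omega$ is homothetic to $a\W$. Moreover $\mu(\R^2)=\mu(\partial^*\Omega)=\mathcal E$.
\end{prop}

\begin{proof}
Once $u$ is constant on $\Omega$, the rest follows from Lemma \ref{lem:lower} and Wulff's theorem. Suppose that no universal threshold for $\delta$ forces $u$ to be constant. Then there is a sequence of potentials with $\delta\to0$, and of limits as in the statement with $u$ not constant on $\Omega$. We omit the index, and $o(1)$ refers to this sequence. By \eqref{eq:inhex} and Lemma \ref{lem:hexagon}, we have $|\W|\to2\sqrt3$, and on the unit circle $\min\gamma\to1$ and $\max\gamma\to2/\sqrt3$.

\underline{Step 1: two inequalities.} Let $\Omega^1$ be the set of points of density one of $\Omega$, and let $M=\mu(\Omega^1)$. Then
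\begin{equation}\label{eq:budget}
\mu(\partial^*\Omega)+M\le\mathcal E.
\end{equation}
For a Lipschitz function $f$ on the circle put $[f]=|D(f(u)\one_\Omega)|(\Omega^1)$. Adding a constant to $f$ does not change $[f]$. By \eqref{eq:BV} we have $|Du|\le C\mu$, and so $[f]\le C\operatorname{Lip}(f)M$. Approximating by trigonometric polynomials in $C^1$ and using \eqref{eq:BV} again, we get
\begin{equation}\label{eq:osc}
[f]\le(2\osc f+o(1))M\qquad\text{for each fixed }f\in C^1,
\end{equation}
where $\osc f=\max f-\min f$.

Let $\m$ be the law of $u$ under the uniform probability measure on $\Omega$. The derivative of $f(u)\one_\Omega$ consists of its part on $\Omega^1$ and its jump on $\partial^*\Omega$. For $f\ge0$, the coarea formula and Wulff's theorem therefore give
\begin{equation}\label{eq:sobolev}
\int_{\partial^*\Omega}f(u)\gamma_{\mathcal K}(\nu)\d\mathcal H^1+(\max\gamma_{\mathcal K})[f]\ge2\sqrt{|\mathcal K||\Omega|}\int_0^\infty\sqrt{\m(f>t)}\d t,
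\end{equation}
where $u$ stands for its inner trace on the boundary.

\underline{Step 2: a dominant orientation.} Along a subsequence, $\m$ converges weakly to some $\m_\infty$. We claim that $\m_\infty$ has an atom of mass greater than $\frac12$. Let $P_0=2\sqrt{\pi|\Omega|}$. Since $\mathcal E/P_0\to(2\sqrt3/\pi)^{1/2}<1.06$, Lemma \ref{lem:lower} and \eqref{eq:budget} eventually give $\Per(\Omega)+M\le1.06P_0$. As $\Per(\Omega)\ge P_0$, we get $M\le0.06P_0$, and so
\[
\Per(\Omega)+4M\le1.24P_0.
\]
If the claim fails, some arc has $\m_\infty$-mass in $[\frac14,\frac34]$. There are then two disjoint compact sets, each of mass greater than $\frac15$. Take $f\in C^1$ with values in $[0,1]$, equal to $0$ near one of them and to $1$ near the other. Eventually $\frac15\le\m(f>t)\le\frac45$ for $0<t<1$. Add \eqref{eq:sobolev} for $f$ and $1-f$, with $\mathcal K$ the unit disc, and use \eqref{eq:osc}. This gives
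\[
\Per(\Omega)+(4+o(1))M\ge\big(\sqrt{1/5}+\sqrt{4/5}\big)P_0>1.34P_0,
\]
a contradiction.

\underline{Step 3: no other orientation.} Write $u=e^{i\theta}$ with $-\pi<\theta\le\pi$. Macroscopic limits can be rotated, so we may place the atom at $\theta=0$. The medians of $\theta$ under $\m$ then tend to $0$. After further rotations tending to the identity, we may assume
\[
\m(0<\theta<1)\le\tfrac12,\qquad\m(-1<\theta<0)\le\tfrac12.
\]
Let $\theta_0=1/250$, and fix two $C^1$ functions $b_0$ and $f$ on the circle as follows. The function $b_0$ has values in $[0,0.14]$, vanishes for $|\theta|\le\theta_0/2$, and equals $0.14$ for $|\theta|\ge\theta_0$. The function $f$ equals $\theta/5$ for $|\theta|\le\theta_0$, vanishes for $|\theta|\ge1$, and satisfies $\theta f\ge0$ and $|f|\le\theta_0$. Let $b_1$ and $b_2$ be the positive and negative parts of $f$. By the coarea formula and \eqref{eq:osc}, eventually
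\[
\m(b_j>0)\le\tfrac12\quad(j=0,1,2),\qquad\sum_j[b_j]=[b_0]+[f]\le0.3M.
\]
Also $\min\gamma\ge0.86\max\gamma$ eventually, and $\gamma$ has Lipschitz constant $\max\gamma$. Hence
\[
\gamma(e^{-i\theta/6}\nu)\ge\big(1-\min\{0.14,|\theta|/5\}\big)\gamma(\nu)\ge(1-b_0-b_1-b_2)\gamma(\nu).
\]
Apply \eqref{eq:sobolev} with $\mathcal K=\W$ to the six nonnegative functions $\frac13-\frac74b_j$ and $\frac34b_j$. Their sum is $1-b_0-b_1-b_2$, so Lemma \ref{lem:lower} yields
\[
\mu(\partial^*\Omega)+\frac52(\max\gamma)\sum_j[b_j]\ge\mathcal E+\mathcal E\sum_j\int_0^\infty\Psi\big(\m(b_j>t)\big)\d t,
\]
where $\Psi(m)=\frac34\sqrt m-\frac74(1-\sqrt{1-m})$. Since $\frac52\cdot1.2\cdot0.3<1$, the left-hand side is at most $\mathcal E$ by \eqref{eq:budget}. On the other hand $\Psi>0$ on $(0,\frac12]$, because there
\[
\frac{1-\sqrt{1-m}}{\sqrt m}=\frac{\sqrt m}{1+\sqrt{1-m}}\le\sqrt2-1<\frac37.
\]
Thus every $b_j$ vanishes $\m$-almost everywhere. This means that $u=1$ on $\Omega$, a contradiction.
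\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence and the bound on the diameter are Lemmas \ref{lem:exist} and \ref{lem:diam}. The convergence of $\W$ to the hexagon follows from \eqref{eq:inhex} and Lemma \ref{lem:hexagon}.

Translate each $X_N$ so that it contains $0$. By \eqref{eq:coercive} and \eqref{eq:rough}, the sequence $(X_N,\sqrt N)$ is admissible. By Proposition \ref{prop:compact} and Corollary \ref{cor:upper}, every subsequence has a further subsequence with a limit $(u,\mu)$ such that
\[
|\Omega|=1/\rho,\qquad\mu(\R^2)=\lim F_N/\sqrt N\le2\sqrt{|\W||\Omega|}.
\]
Proposition \ref{prop:single} gives equality, which proves \eqref{eq:expansion}. It also shows that a rigid motion of the configurations turns $u$ into $\one_{\W_*}$. Hence the infimum of $\|u_N-\one_{\W_*}\|_{L^1}$ over all rigid motions of $X_N$ tends to $0$ along the whole sequence. Choose the motions so that $u_N\to\one_{\W_*}$. The sequence is still admissible.

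The empirical measures converge by Proposition \ref{prop:compact}(ii). So every point of $\W_*$ is a limit of points of $X_N/\sqrt N$, and only $o(N)$ sites lie outside $\sqrt N\,\W_*$. Apply Lemma \ref{lem:diam} in every direction, with $S=\sqrt N\,\Pi\W_*$. Since $\W_*$ is convex, all sites lie within distance $o(\sqrt N)$ of $\sqrt N\,\W_*$. This proves (i).

If (ii) fails at a site $x$, then almost all of $B(x,\frac13)$ lies in the exceptional set of Lemma \ref{lem:typical} for the radius $R+2$ and the accuracy $\eta/2$. These discs are disjoint, so there are $o(N)$ of them. Finally, every limit measure $\mu$ is concentrated on $\partial\W_*$ by Proposition \ref{prop:single}. Together with Proposition \ref{prop:compact}(i), this proves (iii).
\end{proof}

\section{Examples}\label{sec:examples}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
For $\kappa>1$ let
\[
\Phi(t)=\frac{e^{-\kappa t}-\kappa e^{-t}}{\kappa-1}=-e^{-t}\Big(1+\int_0^te^{-(\kappa-1)s}\d s\Big).
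\]
Up to units, both potentials have the form $U(r)=\Phi(p\psi(r))$ with $p\ge p_0$. For the power law, $\psi(r)=\log r$, $p=-a$ and $\kappa=b/a$. For the Morse potential, $\psi(r)=r-1$, $\kappa=\ell_A/\ell_R$, and $p$ is defined by $C_R/C_A=e^{(\kappa-1)p}/\kappa$. We fix $\delta\in(0,\frac14)$ and check the hypotheses for large $p$. All limits below are as $p\to\infty$, uniformly in $\kappa$.

The function $\Phi$ decreases to $\Phi(0)=-1$ and then increases to $0$. From the integral formula and the identity $\Phi'=-\Phi-e^{-\kappa t}$ we get
\begin{equation}\label{eq:Phi}
\Phi(t)\ge-(1+t)e^{-t}\quad(t\in\R),\qquad|\Phi|,|\Phi'|,|\Phi''|\le(1+t)e^{-t}\quad(t\ge1).
\end{equation}
Hence $\sup_{r\ge1.05}r^{20}(|U|+|U'|+|U''|)\to0$. Let $\ell$ minimise $\sum_{v\in\Lambda\setminus\{0\}}U(\ell|v|)$ over $[0.9,1.1]$. Comparison with $\ell=1$ gives $U(\ell)\to-1$, and so $\ell\to1$ by \eqref{eq:Phi}. In particular $\ell$ is a critical point. The potential $V(r)=U(\ell r)/|U(\ell)|$ therefore satisfies Hypothesis \ref{h1}. By \eqref{eq:Phi} it satisfies Hypotheses \ref{h2} and \ref{h4} for large $p$, and $V'(1)\to0$.

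It remains to check Hypothesis \ref{h3}. In the two cases, respectively,
\[
r^2V''=-(p+\kappa p+1)rV'-\kappa p^2V,\qquad V''=-\ell(p+\kappa p)V'-\ell^2\kappa p^2V.
\]
The set $I=\{V\le-\frac12\}$ is an interval which contains $1$ and lies in $(1-\delta,1+\delta)$. For large $p$ these equations give $V''\ge2/\delta$ at every point of $I$ where $|V'|\le3$. Thus, to the right of $1$ in $I$, the derivative $V'$ grows at rate at least $2/\delta$ until it reaches $3$, and it cannot return below $3$. Since $|V'(1)|\le1$, it follows that $V'(1+t)-V'(1)\ge2t/\delta$ for $t\ge0$ with $1+t\in I$. The reverse inequality holds for $t\le0$, by the same argument. Integration gives Hypothesis \ref{h3} on $I$. Outside $I$ we have $V(1+t)>-\frac12$, whereas $-1+V'(1)t+t^2/\delta\le-1+2\delta<-\frac12$ for $|t|\le\delta$.
\end{proof}

\end{document}
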